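# Rasmussen's invariant vanishes on every knot that shares a zero surgery with a slice knot

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $K$ is slice and $S^3_0(K)\cong S^3_0(K')$, then $s(K')=0$ over every field. Nakamura and Ren proved this for homeomorphisms given by special RBG links satisfying a condition on the red component. We need no hypothesis on the homeomorphism. We also prove that Rasmussen's genus bound holds in every homotopy 4-sphere without 1-handles.

## 1. Introduction

Manifolds and surfaces are smooth and oriented. We fix an arbitrary field $\mathbb F$ and write $s$ for the Rasmussen invariant of oriented links over $\mathbb F$ [Ra, BW]. We write $\overline L$ for the mirror of $L$, $U$ for the unknot, $X_0(K)$ for the zero trace, and $X^\circ$ for a closed 4-manifold $X$ minus an open ball.

A link is *H-slice in $X$* if its components bound disjoint disks in $X^\circ$, each null-homologous. A knot is *BPH-slice* if it is H-slice in some $\#^a\mathbb{CP}^2$ and in some $\#^b\overline{\mathbb{CP}}{}^2$. Slice knots are BPH-slice.

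### Previous results

Freedman, Gompf, Morrison and Walker [FGMW] proposed detecting an exotic 4-sphere by finding a knot that is slice in it and has $s\neq0$. Manolescu and Piccirillo [MP] proposed doing this with a pair of knots such that
$$K\text{ is slice},\qquad S^3_0(K)\cong S^3_0(K'),\qquad s(K')\ne0. \tag{$*$}$$
Nakamura [N, Theorem 1.2] showed that their six-parameter family contains no such pair. His most general result [N, Theorem 3.13] assumed an adjunction inequality, which Ren [Re] later proved. Together they give the strongest general result on $(*)$ that I know.

**Theorem (Nakamura, Ren).** *Suppose that $S^3_0(K)\cong S^3_0(K')$ arises from a special RBG link $(R,r)\cup(B,0)\cup(G,0)$, and that either $R$ is BPH-slice or $r\notin[\mathbb{PF}_-(R),\mathbb{PF}_+(R)]$. If $K$ is BPH-slice, then $s(K')=0$.*

Here $\mathbb{PF}_\pm$ are Nakamura's projective slice framings. Dunfield and Gong [DG, Theorem 5.9] use the case $R=U$, and Qin [Q] treats analogues for other integer surgeries. Nakamura also constructed an infinite family of RBG links to which the theorem does not apply.

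For homotopy spheres, it is known that $s$ cannot detect Gluck twists, because these dissolve after a blow-up of either sign [MMSW]. Exotic 4-spheres have recently been announced [O]. As described in [AP], they are detected by skein lasagna modules. We do not use that work.

### New results

**Theorem A.** *If $K$ is slice, or only BPH-slice, and $S^3_0(K)$ is homeomorphic to $S^3_0(K')$, then $s(K')=0$. In particular, no pair satisfies $(*)$.*

*More generally, let $K'$ be joined to a BPH-slice knot by a finite chain of knots in which consecutive terms are concordant or have homeomorphic zero surgeries. Then $s(P(K'))=s(P(U))$ for every satellite pattern $P$.*

This follows from a statement about 4-manifolds. Call a compact connected 4-manifold $W$ *admissible* if
$$s(L_1)\le s(L_0)-\chi(\Sigma)$$
for every null-homologous cobordism $\Sigma\subset (I\times S^3)\#W$ from a nonempty link $L_0$ to a link $L_1$ such that every component of $\Sigma$ meets $L_1$.

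**Theorem B.** *Let $L$ be an $\ell$-component link such that $L$ and $\overline L$ are H-slice in closed admissible manifolds $X$ and $X'$ respectively. Let $E\subset X^\circ$ be the exterior of a system of H-slice disks for $L$, so that $\partial E=S^3_0(L)$. Form $Z$ by attaching $\ell$ 2-handles to $E$, with any framings, along any link representing a basis of $H_1(S^3_0(L))$. Then $Z$ is admissible.*

**Corollary C.** *Let $W$ be a homotopy 4-sphere of one of the following kinds:*

1. *$W$ has a handle decomposition without 1-handles, or one without 3-handles;*
2. *$W=E\cup-X_0(K')$, where $E$ is the exterior of a slice disk in $B^4$.*

*If a knot $J$ bounds a surface of genus $g$ in $W^\circ$, then $|s(J)|\le 2g$.*

The main ingredient is a uniform bound for cables. For a framed link $m$, let $m^{[n]}$ be obtained by replacing each component with $2n$ parallel copies, $n$ oriented each way.

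**Theorem D.** *For all $g,n\geq1$ there is an integer $N(g,n)$ such that*
$$s\big((R,r)^{[n]}\big)\le 1-2n$$
*for every knot $R$ with a Seifert surface of genus $g$ and every framing $r\ge N(g,n)$.*

For a single knot, the existence of such a threshold is easy. The point is that it depends on $R$ only through $g$.

We do not prove that $K'$ is slice. We also do not extend Nakamura's one-sided statements, in which $K$ is assumed H-slice for only one orientation of $\mathbb{CP}^2$.

### Method and credit

Nakamura [N, Lemma 3.5] embeds $E\cup(\text{2-handle})$ in $X^\circ\cup(\text{2-handle})$, and remarks that the attaching curve can be slid over $K$. Cutting a surface along the cocore, as in [MMSW, RW], reduces the problem to the $s$-invariant of a cable of that curve. We use slides to send the framing to infinity while the relevant genus and the number of strands stay fixed. Theorem D then applies.

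The proof of Theorem D uses Rozansky's infinite twist [Ro] and Elias and Hogancamp's idea of taking products of cones of eigenmaps of the full twist [EH]. We derive the versions we need from Ren's computation for torus links.

## 2. Background

### 2.1. The $s$-invariant

We use $s(U)=0$, the formula $s(\overline K)=-s(K)$ for knots, and the formula $s(L\sqcup L')=s(L)+s(L')-1$ for split unions [Ra, BW]. Extending the field does not change $s$, so we assume that $\mathbb F$ is infinite.

**Theorem 2.1** (Ren [Re, Theorem 1.1 and Corollary 1.4]). *The following hold over any field.*

(a) *Orient $M+k$ components of $T(2M,2M)$ one way and $M-k$ the other, where $0\le k\le M$. The resulting link has $s=(2k-1)^2-2(M-k)$.*

(b) *Let $\Sigma\subset(I\times S^3)\#\,b\,\overline{\mathbb{CP}}{}^2$ be a cobordism from $L_0$ to $L_1$, each of whose components meets $L_1$. Then*
$$s(L_1)\le s(L_0)-\chi(\Sigma)-[\Sigma]^2-|[\Sigma]|,$$
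*where $|\cdot|$ is the $L^1$ norm in the standard basis.*

Thus $\#^b\overline{\mathbb{CP}}{}^2$ is admissible for $b\ge0$; this case of (b) is due to [MMSW]. Applying (b) to the annuli that realize a right-handed full twist gives the following.

**(T)** A left-handed full twist along a disk meeting a link algebraically $0$ or $\pm1$ times does not decrease $s$.

Any crossing can be changed by a left-handed full twist on two adjacent strands: view the crossing as a positive braid generator and multiply by its inverse square. For a framed link $m$, this lowers each framing by at most $4$. By (T), it does not decrease $s(m^{[n]})$.

Unknot a knot $R$ in this way, and then lower its framing to zero by further left-handed twists. This shows that
$$s\big((R,r)^{[n]}\big)\le1-2n\quad\text{for all $r$ large enough, depending on $R$.}\tag{2.1}$$

### 2.2. Complexes of tangles

We use Bar-Natan's complexes [BN1, BN2] for the Frobenius algebra $V=\mathbb F[h,x]/(x^2-hx)$ over $\mathbb F[h]$. The elements $1,x\in V$ have quantum degrees $1,-1$, and multiplication by $h$ has degree $-2$. Setting $h=1$ gives the filtered complex defining $s$. Outside characteristic 2 it is equivalent to Lee's complex [MTV].

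All complexes are bounded. Their terms are sums of shifted crossingless diagrams, with closed circles removed by delooping. The grading normalization depends only on the numbers of positive and negative crossings. We write $CC'$ for $C$ stacked on top of $C'$, and $\mathbf 1$ for the trivial braid. We use these standard facts.

**(K1)** Isotopic oriented tangles have homotopy equivalent complexes. Complexes, maps and homotopies can be glued in the plane. Maps supported in disjoint boxes commute if one has even homological degree.

**(K2)** A degree-zero endomorphism of a circle-free crossingless diagram is a scalar.

**(K3)** For a braid $B$ on $2M$ strands, $\operatorname{Hom}(\mathbf 1,B)$ is the complex of the closure of $B$ with quantum degrees lowered by $2M$. This identification respects dots.

**(K4)** Set $h=1$ and fix a checkerboard shading. Label a local orientation of a strand by the idempotent $x$ if the shaded region is on its left, and by $1-x$ otherwise. After idempotent completion, the complex of a tangle splits up to homotopy into one summand for each orientation. That summand is the oriented resolution with these labels, and it lies in homological degree zero in that orientation's normalization. Such labelled diagrams have endomorphism ring $\mathbb F$, and two with the same boundary labels are isomorphic.

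Fact (K4) is from [BM], whose proof works in every characteristic with the idempotents $x$ and $1-x$. For a link, it gives a basis of homology at $h=1$ indexed by orientations. The projection $e_o$ onto the line of an orientation $o$ is induced by placing the corresponding idempotent at one point of each component.

Let $o$ be an orientation of the top endpoints of a complex $C$. Write $C^o$ for the summand of $C|_{h=1}$ cut out by the corresponding idempotents. A map $f$ is *$o$-invertible* if $f^o$ is a homotopy equivalence. This property is preserved by composition and by stacking $f$ on top of another complex.

**Lemma 2.2.** *Let $L$ be a link with orientation $o$, and let $q$ have the parity of its number of components. Then $s(\overline L)\le1-q$ if and only if the homology of $L$ over $\mathbb F[h]$ contains a class $z$ of bidegree $(0,q)$ with $e_oz\ne0$ at $h=1$.*

*Proof.* By definition, $s(\overline L)-1$ is the filtration degree of the canonical generator of $\overline L$. The filtered complexes of $L$ and $\overline L$ are dual, compatibly with dots. So this degree is at most $-q$ exactly when the generator pairs nontrivially with a cycle of $L$ in filtration level at least $q$. Such cycles are the specializations of homogeneous cycles of quantum degree $q$. The pairing is nonzero exactly when $e_oz\ne0$. ∎

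## 3. Maps into the full twist

Fix $M\ge1$. An orientation of $2M$ parallel strands is *balanced* if $M$ strands point each way. Let $F=F_{2M}$ be the complex of the **left-handed** full twist on $2M$ strands, normalized by a balanced orientation unless we say otherwise.

The *through-degree* of a crossingless diagram is its number of arcs from bottom to top. Stacking cannot increase it. A *cup diagram* is a circle-free crossingless diagram with $2M$ top endpoints and no arc joining two bottom endpoints. A diagram $Y$ with $2M$ top endpoints and through-degree $2k$ factors as $\Gamma Y'$, where $\Gamma$ is a cup diagram with $2k$ bottom endpoints. We call $\Gamma$ the *top half* of $Y$.

For a cup diagram $\Gamma$ of through-degree $2k$, an isotopy gives
$$F^p\,\Gamma\simeq\Gamma\,F_{2k}^p,\tag{3.1}$$
where both sides are normalized using the same orientation of $\Gamma$. In the cube of $F^p_{2k}$, the vertex of highest homological degree is $\mathbf 1$, and all other vertices have smaller through-degree. This highest vertex has:

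- homological degree $2k^2p$ in the balanced normalization;
- homological degree $0$ and quantum shift $-2k(2k-1)p$ when all $2k$ strands are parallel.

For a homogeneous chain map $\beta:\mathbf 1\to F$, let $\beta^{(p)}:\mathbf 1\to F^p$ be the result of applying $\beta$ a total of $p$ times, each time on top. Let $\operatorname{Fib}(\beta^{(p)})$ be its mapping cone, shifted so that the projection $\operatorname{Fib}(\beta^{(p)})\to\mathbf 1$ has bidegree $(0,0)$.

**Lemma 3.1.**

(a) *There is a chain map $\alpha:\mathbf 1\to F$ of bidegree $(0,0)$ that is $o$-invertible for every balanced $o$. If $Y$ has through-degree zero, then $\operatorname{Cone}(\alpha)Y$ is contractible.*

(b) *For each cup diagram $\Gamma$ of through-degree $2k>0$, there is a homogeneous chain map $\beta_\Gamma:\mathbf 1\to F$ of homological degree $2k^2$ with the following property. For all $p\ge1$, the complex $\operatorname{Fib}(\beta_\Gamma^{(p)})\Gamma$ is equivalent to one whose terms have through-degree less than $2k$.*

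*Proof.* Let $o$ have $M+k$ upward and $M-k$ downward strands, and temporarily normalize $F$ by $o$. The closure of $F$ is the mirror of $T(2M,2M)$. Theorem 2.1(a) and Lemma 2.2 give a class of bidegree $(0,\,2M-2k(2k-1))$ with nonzero $o$-component.

By (K3), this class gives a chain map $\beta_o:\mathbf 1\to F$ of bidegree $(0,-2k(2k-1))$ whose $o$-summand is not null-homotopic. By (K4), $\beta_o$ is $o$-invertible. The orientation $o$ has $2k^2$ more negative crossings than a balanced one. So $\beta_o$ has homological degree $2k^2$ in the balanced normalization.

(a) For each balanced $o$, failure of $o$-invertibility is a proper linear condition on maps of bidegree $(0,0)$. Since $\mathbb F$ is infinite, some $\alpha$ avoids all these conditions.

Let $\Gamma$ be a cup diagram of through-degree zero. By (3.1) and (K2), the map $\alpha\Gamma:\Gamma\to F\Gamma\simeq\Gamma$ is a scalar. If $o$ comes from an orientation of $\Gamma$, then this map is $o$-invertible and $\Gamma^o\neq0$. The scalar is therefore nonzero, which proves (a).

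(b) Orient $\Gamma$ with all through strands upward. Let $o$ be the induced orientation of its top endpoints, and put $\beta_\Gamma=\beta_o$. In this normalization, the map
$$\beta_o^{(p)}\Gamma:\Gamma\longrightarrow F^p\Gamma\simeq\Gamma F_{2k}^p$$
lands in the highest vertex, and its quantum degree equals the shift of that vertex. By (K2) it is a scalar, and the scalar is nonzero by $o$-invertibility. Cancelling this isomorphism in the cone leaves only terms of smaller through-degree. ∎

In the next two proofs, we view a complex as an iterated cone of its terms and replace each piece by an equivalent complex.

List the cup diagrams of positive through-degree as $\Gamma_1,\dots,\Gamma_t$, in order of non-increasing through-degree.

**Lemma 3.2.** *Choose any $p_i\ge1$, and put $Q_i=\operatorname{Fib}(\beta_{\Gamma_i}^{(p_i)})$. Then $Q_t\cdots Q_1$ is equivalent to a bounded complex whose terms have through-degree zero.*

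*Proof.* We show inductively that $Q_i\cdots Q_1$ is equivalent to a complex in which no term has top half among $\Gamma_1,\dots,\Gamma_i$. Let $Y$ be a term at stage $i-1$. Its through-degree is at most that of $\Gamma_i$.

If its top half is $\Gamma_i$, then Lemma 3.1(b) replaces $Q_iY$ by terms of smaller through-degree. Otherwise, (3.1) replaces $Q_iY$ by shifts of $Y$ and terms of smaller through-degree than $Y$. In both cases, all the resulting terms are allowed at stage $i$. ∎

**Lemma 3.3.** *There is a constant $c=c(M)$ such that the following hold for all $N\ge0$.*

(a) *$F^N$ is equivalent to a complex $G_N$ whose terms in homological degrees below $2N-c$ have through-degree zero.*

(b) *$\operatorname{Cone}(\alpha)F^N$ is equivalent to a complex supported in homological degrees at least $2N-c$.*

*Proof.* We claim that $G_N$ can be chosen so that every term of through-degree $2k>0$ has homological degree at least
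$$2N-(2M^2+2)(M-k).$$
This holds for $N=0$. By (3.1), multiplying by $F$ replaces a term $Y$ of through-degree $2k$ with two kinds of terms. One is $Y$ itself, raised in degree by $2k^2$. The others have smaller through-degree and are lowered in degree by at most $2M^2$. The claim, and hence (a), follows by induction.

The terms of $G_N$ in degrees at least $2N-c$ form a subcomplex. Multiplying the quotient by $\operatorname{Cone}(\alpha)$ gives a contractible complex, by Lemma 3.1(a). This proves (b), after increasing $c$. ∎

## 4. Proof of Theorem D

Fix $n$. A *cable diagram* $D$ is the blackboard $2n$-cable of an oriented knot diagram $d\subset S^2$, with $n$ strands oriented each way. It comes with a marked *twist box*, a rectangle meeting $d$ in one vertical arc.

Let $H_N(D)$ be the bigraded homology obtained by inserting $F_{2n}^N$ in the twist box. The map $\alpha$ induces $H_N(D)\to H_{N+1}(D)$, and we set
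$$\mathcal H(D)=\varinjlim_N H_N(D).$$

A *site* is a rectangle, disjoint from the twist box, that meets $d$ in two vertical arcs. It therefore meets $D$ in $4n$ strands. A site is *reversing* if the two arcs of $d$ are oppositely oriented. We use the notation $H_N$ and $\mathcal H$ also when complexes are inserted at disjoint sites. Direct limits are exact, so cones at sites give long exact sequences for $\mathcal H$.

Inserting $F_{4n}$ at a site gives another cable diagram, up to an isotopy inside that site. The underlying knot acquires a two-strand full twist and a kink on each strand. Reversing sites remain reversing.

We will use the following observation to control gradings. When two bundles with balanced orientations cross, exactly half of the resulting crossings are positive. So all orientations that are balanced on the bundles give the same normalization.

**Lemma 4.1.** *Let $D'$ be obtained by inserting $F_{4n}$ at a site of $D$. Then $\alpha$, applied at that site, induces an isomorphism $\mathcal H(D)\to\mathcal H(D')$.*

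*Proof.* First put a diagram $Y$ of through-degree zero in the twist box. The resulting link lies on the framing annulus of the knot and misses a spanning arc. It thus lies in an embedded disk and is an unlink. Moreover, each of its orientations is balanced on every bundle.

This applies to both $D$ and $D'$, with the same number $u$ of components. Both homologies are therefore $V^{\otimes u}$, with the standard grading.

At $h=1$, split both complexes according to the labels at the top of the site. The unbalanced summands have zero homology by (K4), and $\alpha$ is an equivalence on the balanced ones. Hence $\alpha$ induces a degree-zero map $V^{\otimes u}\to V^{\otimes u}$ that is invertible at $h=1$. Its determinant over $\mathbb F[h]$ is homogeneous of degree zero, so it is a nonzero scalar. The cone of this map of closed-diagram complexes is therefore acyclic.

Now put $G_N$ from Lemma 3.3(a) in the twist box. Its terms below degree $2N-c$ contribute an acyclic quotient of the cone. So the cone has no homology below degree $2N-c'$, where $c'$ depends on $D$ but not on $N$. Letting $N\to\infty$ proves the lemma. ∎

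**Lemma 4.2.** *Let $\beta:\mathbf 1\to F_{4n}$ have positive even homological degree. Applied at a reversing site $\sigma$ of a cable diagram, $\beta$ induces the zero map on $\mathcal H$.*

*Proof.* Since $d$ is a knot and $\sigma$ is reversing, an arc $\gamma$ of $d$ outside $\sigma$ joins the two bottom endpoints of $\sigma$. Change crossings so that $\gamma$ is descending and lies over the rest of $d$.

As in §2.1, we make these changes by inserting $F_{4n}$ at sites next to the crossings. The maps $\alpha$ at these sites commute with $\beta$. By Lemma 4.1 they are isomorphisms on $\mathcal H$, for both the source and the target of $\beta$. It therefore suffices to treat the changed diagram.

Fix $N$, and regard the contents of the twist box as ordinary crossings. After an isotopy of the tangle in the disk $S^2\setminus\sigma$, the cable of $\gamma$ sits directly below $\sigma$ and has the form $B\Gamma_0$. Here $\Gamma_0$ consists of $2n$ nested cups, and $B$ is a pure braid recording the framing of $\gamma$. The homotopy equivalence given by this isotopy is supported outside $\sigma$, so it commutes with $\beta$.

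The full twist is central, and every orientation of $\Gamma_0$ is balanced. Thus we have, with no homological shift,
$$FB\Gamma_0\simeq BF\Gamma_0\simeq B\Gamma_0 .$$
Stacking with $B$ is an equivalence of homotopy categories. Hence $\beta B\Gamma_0$ corresponds to a chain map $\Gamma_0\to\Gamma_0$ of nonzero homological degree. Such a map vanishes, because $\Gamma_0$ is concentrated in one degree. So $\beta$ induces zero on $H_N$ for every $N$. ∎

**Lemma 4.3.** *Let $\sigma_1,\dots,\sigma_w$ be disjoint reversing sites of $D$. Let $\beta_1,\dots,\beta_w:\mathbf 1\to F_{4n}$ be homogeneous chain maps of positive even homological degree. Form $\widetilde D$ by inserting $\operatorname{Fib}(\beta_i^{(2^{i-1})})$ at $\sigma_i$ for each $i$. Then the projections induce a bidegree-preserving surjection*
$$\mathcal H(\widetilde D)\to\mathcal H(D).$$

*Proof.* Let $\Theta$ be any cable diagram with fibres of maps $\mathbf 1\to F^p$ inserted at $a$ sites. Let $\beta$ be as in Lemma 4.2. We claim that $\beta^{(2^a)}$, applied at a further reversing site, is zero on $\mathcal H(\Theta)$.

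The case $a=0$ is Lemma 4.2. For $a>0$, replace one fibre by $\mathbf 1$ and by $F^p$ to obtain $\Theta'$ and $\Theta''$. Each has $a-1$ fibres. Up to shifts, there is an exact sequence
$$\mathcal H(\Theta'')\to\mathcal H(\Theta)\to\mathcal H(\Theta'),$$
natural for maps at the further site. Let $z\in\mathcal H(\Theta)$. By induction, $\beta^{(2^{a-1})}z$ maps to zero in the third term of the corresponding sequence, so it comes from the first term. A second application of $\beta^{(2^{a-1})}$ kills it, again by induction. This proves the claim.

Now insert the fibres one at a time. After $i-1$ insertions, $\beta_i^{(2^{i-1})}$ induces zero. The long exact sequence shows that the projection from its fibre is surjective on $\mathcal H$. ∎

**Proof of Theorem D.** Draw a genus $g$ Seifert surface $A$ for $\overline R$ as a planar disk with $2g$ flat bands. The bands may cross themselves and one another, and twists are drawn as curls. The resulting diagram $d$ of $\partial A$ has writhe zero.

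Draw its cable $D$ in a collar of $\partial A$ in $A$, with the twist box in the disk part. Then $H_N(D)$ is the homology of the mirror of $(R,N)^{[n]}$.

*Step 1: cutting the bands.* Take $M=2n$ in Lemma 3.2. On each band, place $t$ consecutive sites spanning its width. These sites are reversing. Assign to them the maps $\beta_{\Gamma_1},\dots,\beta_{\Gamma_t}$, from bottom to top, and form $\widetilde D$ as in Lemma 3.3 with $w=2gt$.

By Lemma 3.2, the complex inserted on each band is equivalent to a bounded complex of through-degree zero diagrams. These $2g$ complexes depend only on $g$ and $n$. Choose $b=b(g,n)$ so that the sum of their lowest homological degrees is at least $-b$.

*Step 2: uniform stabilization.* Choose one term from each of these complexes, and put any crossingless diagram in the twist box. The resulting link lies on $A$ and misses a cocore of each band. It therefore lies in an embedded disk and is an unlink.

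Every orientation of this link is balanced on each band, and all crossings are between bands. Our normalization is thus the standard one, and its homology lies in homological degree zero.

Consequently, if a complex supported in degrees at least $y$ is inserted in the twist box of $\widetilde D$, the total homology is supported in degrees at least $y-b$. Apply this to $\operatorname{Cone}(\alpha)F_{2n}^N$, using Lemma 3.3(b). The map
$$H_N(\widetilde D)\to H_{N+1}(\widetilde D)$$
is then onto in homological degree zero whenever $2N>b+c(n)$. Choose $N(g,n)\geq0$ satisfying this inequality. It does not depend on $R$.

Let $r\ge N(g,n)$. In homological degree zero, $H_r(\widetilde D)\to\mathcal H(\widetilde D)$ is onto. So is $\mathcal H(\widetilde D)\to\mathcal H(D)$, by Lemma 4.3. Their composite factors through $H_r(D)$. Hence
$$H_r(D)\to\mathcal H(D)\quad\text{is onto in homological degree zero.}\tag{4.1}$$

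*Step 3: the required class.* Let $o$ be the orientation of the cable. By (2.1) and Lemma 2.2, for some large $N$ there is $z\in H_N(D)$ of bidegree $(0,2n)$ with $e_oz\ne0$ at $h=1$.

By (4.1), some $z'\in H_r(D)$ of the same bidegree has the same image as $z$ at a later stage of the direct system. The maps in the system commute with $e_o$. At $h=1$ they are isomorphisms on its image, because $\alpha$ is $o$-invertible. Thus $e_oz'\ne0$ at $h=1$. Lemma 2.2 gives $s((R,r)^{[n]})\le1-2n$. ∎

## 5. Sliding over an H-slice link

**Proposition 5.1.** *Let $\Lambda=K_1\cup\dots\cup K_\ell$ be H-slice in a closed admissible manifold $W$. Let $m=m_1\cup\dots\cup m_\ell$ be a framed link in the exterior of $\Lambda$, with $m_i$ homologous to the meridian $\mu_i$ of $K_i$. For each $n\ge1$, the framed link $m$ is isotopic in $S^3_0(\Lambda)$ to a framed link $m'$ in the exterior of $\Lambda$ which, viewed in $S^3$, satisfies*
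$$s\big(m'^{[n]}\big)\le1-2n\ell .$$

*Proof.* *Step 1: choosing surfaces.* Let $T_i=\partial\nu(K_i)$, and choose a short arc $\delta_i\subset\mu_i\subset T_i$. Isotope $m_i$ to be the union of $\mu_i\setminus\operatorname{int}\delta_i$ and a properly embedded arc $\gamma_i$ in the exterior of $\Lambda$.

The loop $\gamma_i\cup\delta_i$ is null-homologous in the exterior, so it is a product of commutators. For some $g\ge1$, we can therefore choose disjoint embedded surfaces $A_i$ in the exterior such that:

- $A_i$ is a genus $g$ surface with one boundary component, made of a small disk and $2g$ thin bands;
- $A_i$ meets the boundary tori exactly in $\delta_i\subset\partial A_i$;
- $\gamma_i$ is homotopic rel endpoints, in the exterior, to $\partial A_i\setminus\operatorname{int}\delta_i$.

To do so, let the cores of the bands represent the entries of the commutators. A generic choice of the homotopies consists of isotopies and a finite number $u$ of crossing changes among the arcs $\gamma_i$. The numbers $g$ and $u$ are now fixed.

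*Step 2: raising the framings.* Let $\lambda_i\subset T_i$ be a Seifert longitude that misses $\delta_i$ and meets $\mu_i$ once. For $j\ge0$, Dehn twist $\mu_i$ along $\lambda_i$ to obtain a curve $S_i^j\supset\delta_i$ in the class $\mu_i+j\lambda_i$. Put
$$m_i^j=(S_i^j\setminus\operatorname{int}\delta_i)\cup\gamma_i .$$

The curve $\lambda_i$ bounds a meridian disk of the surgery solid torus. Pushing across this disk isotopes $m_i^j$ to $m_i^{j+1}$ in $S^3_0(\Lambda)$, crossing the core of that solid torus once. This is a handle slide over the $0$-framed knot $K_i$. It raises the framing coefficient by $2\operatorname{lk}(m_i^j,K_i)=2$ [GS, §5.1].

Thus, if $m_i$ has framing $f_i$, then $m$ is isotopic in $S^3_0(\Lambda)$ to $m^j$ with framings $f_i+2j$. Choose $j$ so that
$$f_i+2j-4u\ge N(g,n)\quad\text{for all }i.$$
Set $m'=m^j$ and $S=\bigcup_iS_i^j$. From now on we work in $S^3$ and bound $s(m'^{[n]})$ from above.

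*Step 3: replacing the arcs.* Perform the $u$ crossing changes of Step 1 by left-handed twists. By §2.1, this does not decrease the $s$-invariant of the cable. The new link is obtained from $S$ by replacing each $\delta_i$ with the rest of $\partial A_i$. Its framings $r_i$ are at least $N(g,n)$.

Arrange that the framing agrees with the surface framing along $\partial A_i$, putting all extra twisting on $S$. The cable then runs along each band as $4n$ parallel strands, $2n$ in each direction.

*Step 4: freeing the bands.* We can pass a band through a band, including itself, by a left-handed full twist on $8n$ strands of the cable. The algebraic intersection number with the twisting disk is zero.

We can also pass a band through a *single strand* of the cable by a left-handed full twist on $4n+1$ strands. Here the algebraic intersection number is $\pm1$. Doing this $2n$ times passes the band through $S$.

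Both moves are available for either direction of passage. By (T), neither decreases the $s$-invariant of the cable. Their only other effect is to add full twists to the bands. They leave the coefficients $r_i$ unchanged, since the two edges of a band are oppositely oriented.

Use these moves to bring all the bands of $A_i$ into a small ball next to $\delta_i$. The result is $S$ with a local knot $R_i$ tied in its $i$th component, still with framings $r_i$. Call this framed link $m''$. Each $R_i$ bounds a Seifert surface of genus $g$, and
$$s(m'^{[n]})\le s(m''^{[n]}).$$
The knots $R_i$ depend on $j$. This is why we need the uniformity in Theorem D.

*Step 5: removing $S$.* Let $\Delta_i\subset W^\circ$ be H-slice disks for $\Lambda$. They induce the Seifert framings. So $S_i^j$ is a $(j,\pm1)$ torus knot in the 3-sphere $\partial(\Delta_i\times D^2)$. It is unknotted there and bounds a disk in $\Delta_i\times D^2$. The class of this disk is $j[\Delta_i]=0$. Hence $S$ is H-slice in $W$.

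Puncturing these disks gives disjoint null-homologous annuli in $(I\times S^3)\#W$ from the unlink to $S$. Tie $R_i$ into the $i$th annulus along a spanning arc. This gives null-homologous annuli from the split union $\bigsqcup_iR_i$ to $m''$. Such annuli preserve framing coefficients.

Take $2n$ parallel copies of each annulus, $n$ with each orientation. Admissibility of $W$, the split union formula and Theorem D give
$$s(m''^{[n]})\le\sum_{i=1}^{\ell}s\big((R_i,r_i)^{[n]}\big)-(\ell-1)\le1-2n\ell .\qquad∎$$

## 6. Proofs of the main results

**Proof of Theorem B.** The linking numbers of $L$ vanish, so its meridians form a basis of $H_1(S^3_0(L))$. After sliding, reordering and reorienting the 2-handles, we may assume that the attaching link $m$ lies in the exterior of $L$ and that $m_i$ is homologous to the $i$th meridian.

Let $\Sigma\subset(I\times S^3)\#Z$ be a cobordism from $L_0$ to $L_1$ as in the definition of admissibility. Take the connected sum in the interior of $E$. Isotope $\Sigma$ to meet each 2-handle in parallel copies of its core. Since $\Sigma$ is null-homologous, the two orientations occur equally often. After adding cancelling pairs by finger moves, each handle contains $n$ copies of each orientation, for some $n\ge1$.

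Remove these $2n\ell$ disks. We obtain a surface in $(I\times S^3)\#E$ whose additional boundary is $m^{[n]}\subset\partial E$.

Apply Proposition 5.1 to $\Lambda=\overline L$ and the mirror of $m$, suitably oriented, with this value of $n$. Mirroring back, we find that $m$ is isotopic in $\partial E$ to a framed link $m'\subset S^3\setminus\nu(L)$ with
$$s\big(\overline{m'^{[n]}}\big)\le1-2n\ell .$$
Extend this isotopy over a collar of $\partial E$. The additional boundary of our surface is now $m'^{[n]}$, which lies in $\partial X^\circ$. So the surface is properly embedded in $(I\times S^3)\#X^\circ$.

Drill out an arc from $\partial X^\circ$ to $\{0\}\times S^3$ that misses the surface. This produces a cobordism
$$\Sigma'\subset(I\times S^3)\#X\quad\text{from}\quad L_0\sqcup\overline{m'^{[n]}}\quad\text{to}\quad L_1.$$
The mirror appears because $\partial X^\circ$ has become part of the incoming boundary.

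Every component of $\Sigma'$ meets $L_1$, since we only removed disks from $\Sigma$. Also, $[\Sigma']$ is the image of $[\Sigma]=0$ under the map
$$Z\hookrightarrow X^\circ\cup_{m'}(\text{2-handles})\longrightarrow X$$
that collapses $\partial X^\circ$ and the handles to a point. So $\Sigma'$ is null-homologous. Admissibility of $X$ now gives
$$s(L_1)\le\big(s(L_0)+(1-2n\ell)-1\big)-\big(\chi(\Sigma)-2n\ell\big)=s(L_0)-\chi(\Sigma).\qquad∎$$

**Proof of Theorem A.** Let $\mathcal K$ be the set of knots $K$ such that each of $K$ and $\overline K$ is H-slice in some closed admissible manifold. By Theorem 2.1(b), it contains the BPH-slice knots. It is closed under mirroring and concordance.

We show that $\mathcal K$ is also closed under zero-surgery homeomorphisms. Let $K\in\mathcal K$ and let $\phi:S^3_0(K)\to S^3_0(K')$ be a homeomorphism. We may take $\phi$ to be smooth. After mirroring $K'$ if necessary, we may also assume that it preserves orientation.

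Let $E$ be the exterior of an H-slice disk for $K$ in a closed admissible manifold $X$, and set
$$W=E\cup_\phi-X_0(K').$$
Turning the trace upside down shows that $W^\circ$ is $E$ with one 2-handle attached along $\phi^{-1}(\mu_{K'})$. This curve generates $H_1(\partial E)$. By Theorem B, $W^\circ$ is admissible. So is $W$, since any surface misses a ball.

The cocore of this handle is a disk in $W^\circ$ bounded by $K'$. We check that it is null-homologous, as in [MP]. Its class in $H_2(W)$ is the image of a generator of $H_2(X_0(K'))$, and hence of a generator of $H_2(\partial E)$. That generator vanishes in $H_2(X^\circ)$, because the disk for $K$ is null-homologous. The map $H_2(E)\to H_2(X^\circ)$ is injective, because $H_3(X^\circ,E)=0$. So the generator already vanishes in $H_2(E)$.

Thus $K'$ is H-slice in the admissible manifold $W$. The same argument applies to $\overline K$ and $\overline{K'}$, so $K'\in\mathcal K$.

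Every knot $K'$ in the statement of Theorem A therefore lies in $\mathcal K$. Puncturing an H-slice disk gives a null-homologous concordance from $U$ to $K'$ in an admissible manifold. Its satellite is a null-homologous concordance from $P(U)$ to $P(K')$. Hence $s(P(K'))\le s(P(U))$.

Applying this to $\overline{K'}$ and the mirror pattern gives the opposite inequality. The identity pattern gives $s(K')=0$. ∎

**Proof of Corollary C.** In case (1), turn the decomposition upside down if necessary, so that it has no 3-handles, and cancel any extra 0-handles. Then $W^\circ$ is obtained from $\natural^\ell(S^1\times B^3)$ by attaching $\ell$ 2-handles along a basis of first homology. The manifold $\natural^\ell(S^1\times B^3)$ is the exterior of the standard disks for the unlink. So Theorem B, with $X=X'=S^4$, shows that $W$ is admissible.

In case (2), $W$ is admissible by the proof of Theorem A. In both cases the same argument applies to $-W$.

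Puncturing a genus $g$ surface for $J$ gives a cobordism from $U$ to $J$ of Euler characteristic $-2g$. It is null-homologous because $H_2(W)=0$. Hence $s(J)\le2g$. Reversing the orientation of $W$ gives $-s(J)\le2g$. ∎

## References

- [AP] A. Akhmedov and B. D. Park, *Homotopy four-spheres, projective planes, and circle surgery*, arXiv:2612.08655.
- [BM] D. Bar-Natan and S. Morrison, *The Karoubi envelope and Lee's degeneration of Khovanov homology*, Algebr. Geom. Topol. 6 (2006).
- [BN1] D. Bar-Natan, *Khovanov's homology for tangles and cobordisms*, Geom. Topol. 9 (2005).
- [BN2] D. Bar-Natan, *Fast Khovanov homology computations*, J. Knot Theory Ramifications 16 (2007).
- [BW] A. Beliakova and S. Wehrli, *Categorification of the colored Jones polynomial and Rasmussen invariant of links*, Canad. J. Math. 60 (2008).
- [DG] N. Dunfield and S. Gong, *Ribbon concordances and slice obstructions: experiments and examples*, arXiv:2512.21825.
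- [EH] B. Elias and M. Hogancamp, *Categorical diagonalization of full twists*, arXiv:1801.00191.
- [FGMW] M. Freedman, R. Gompf, S. Morrison and K. Walker, *Man and machine thinking about the smooth 4-dimensional Poincaré conjecture*, Quantum Topol. 1 (2010).
- [GS] R. Gompf and A. Stipsicz, *4-Manifolds and Kirby Calculus*, AMS, 1999.
- [MMSW] C. Manolescu, M. Marengon, S. Sarkar and M. Willis, *A generalization of Rasmussen's invariant, with applications to surfaces in some four-manifolds*, Duke Math. J. 172 (2023).
- [MP] C. Manolescu and L. Piccirillo, *From zero surgeries to candidates for exotic definite 4-manifolds*, J. Lond. Math. Soc. 108 (2023).
- [MTV] M. Mackaay, P. Turner and P. Vaz, *A remark on Rasmussen's invariant of knots*, J. Knot Theory Ramifications 16 (2007).
- [N] K. Nakamura, *Trace embeddings from zero surgery homeomorphisms*, arXiv:2203.14270.
- [O] OpenAI, *Exotic four-spheres detected by Khovanov homology*, preprint, 2026.
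- [Q] Q. Qin, *An RBG construction of integral surgery homeomorphisms*, arXiv:2308.04681.
- [Ra] J. Rasmussen, *Khovanov homology and the slice genus*, Invent. Math. 182 (2010).
- [Re] Q. Ren, *Lee filtration structure of torus links*, arXiv:2305.16089.
- [Ro] L. Rozansky, *A categorification of the stable SU(2) Witten–Reshetikhin–Turaev invariant of links in $S^2\times S^1$*, arXiv:1011.1958.
- [RW] Q. Ren and M. Willis, *Khovanov homology and exotic 4-manifolds*, arXiv:2402.10452.
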